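\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithmic}
\usepackage[boxed]{algorithm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\Ex}{\mathbf{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\polylog}{\mathrm{polylog}}

\begin{document}

\title{Constrained Signaling with Unknown Valuations:\\ Saying Nothing Is an Optimal Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An auctioneer who may describe his good by one of $k$ signals obtains a $1/k$ fraction of the optimal welfare by revealing nothing at all. We show that this guarantee cannot be improved, even when the bidders' valuations are drawn i.i.d.\ from an explicit prior. Unless NP has quasi-polynomial time algorithms, there is no $(k-\eps)$-approximation for welfare or for revenue, for any $k\ge2$ and $\eps>0$. This answers a question of Dughmi, Immorlica and Roth. The same proof shows that the trivial factor of $2$ is optimal for $2$-catalog segmentation, which Kleinberg, Papadimitriou and Raghavan left open in 1998. The best previous bound for that problem excluded only an approximation scheme, and under a stronger assumption. Both results follow from the hardness of recognizing averaging samplers, which we prove using a PCP whose proofs are alternating multilinear forms.
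\end{abstract}

\section{Introduction}

A fish market sells its catch one crate at a time, to buyers who bid from a gallery and never look inside. All they see is a stamp on the lid, and the market owns two stamps. Today a restaurant wants small oily fish and a cannery wants anything easy to fillet. Tomorrow there will be other buyers with other tastes. Which crates should get which stamp? A lazy manager would use one stamp for everything. This is never off by more than a factor of two, since a buyer values the whole catch at least as much as the part bearing either stamp. One would expect a diligent manager with a computer to be able to guarantee more.

Dughmi, Immorlica and Roth~\cite{DIR} formalized this as \emph{communication-constrained signaling}. An item is drawn from a known distribution, the auctioneer announces one of $k$ signals about it according to a public rule, and a second-price auction follows. When the auctioneer knows the valuations, they showed that the optimal approximation ratio for welfare is $e/(e-1)$. An auctioneer, however, usually has only a prior over valuations. For general priors they asked whether any nontrivial guarantee is possible for welfare or revenue. Cheng, Cheung, Dughmi and Teng~\cite{CCDT} later recovered the ratio $e/(e-1)$ in quasi-polynomial time, at an additive loss of $\eps$ times the largest value. That loss swamps the welfare when each bidder wants only a small fraction of the items, as is typical of targeted advertising.

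We answer the question in the most standard Bayesian model, where the bidders are independent and identically distributed. \emph{Unless NP has quasi-polynomial time algorithms, no algorithm improves on the factor $k$ obtained by revealing nothing} (Theorem~\ref{thm:signal}). It is hard to distinguish markets in which $k$ signals multiply the revenue by almost $k$ from markets in which far more signals raise the welfare by almost nothing. This holds for every $k\geq 2$, with valuations in $\{0,1\}$, and against quasi-polynomial time algorithms. In particular, the additive loss in~\cite{CCDT} cannot be removed.

The i.i.d.\ case is closely tied to an older problem. In \emph{catalog segmentation}, introduced by Kleinberg, Papadimitriou and Raghavan~\cite{KPR}, a retailer prints $k$ catalogs of a given size and mails each customer the one containing the most products she likes. A single catalog of best sellers is a $k$-approximation, and they asked whether one can do better for $k=2$. We show that one cannot, for any $k$ and under the same assumption (Theorem~\ref{thm:catalog}).

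The obstacle in both problems is that nothing forces a solution to be spread out. A catalog can spend all of its pages on a tiny part of the instance. To rule this out, we need a family of sets such that, if a given formula is unsatisfiable, \emph{every} subset of the ground set is sampled accurately by all but a minute fraction of the family. If the formula is satisfiable, a much larger fraction of the family should lie almost entirely inside each of $k$ disjoint subsets. Our main technical result (Theorem~\ref{thm:sampler}) constructs such families. Its only external ingredient from PCP theory is the hardness of approximating the minimum distance of a code. The reduction takes quasi-polynomial time, so we do not obtain NP-hardness.

\paragraph{Related Work}
Algorithmic signaling in second-price auctions began with Emek et al.~\cite{EFGLT} and Miltersen and Sheffet~\cite{MS}, who place no limit on the number of signals. Badanidiyuru, Bhawalkar and Xu~\cite{BBX} show that exponentially many signals may be needed to approximate the unconstrained optimum. Limited communication with a single receiver is studied in~\cite{DKQ,GHHS}.

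For $2$-catalog segmentation, ratios below $2$ are known for dense instances~\cite{KPR} and for catalogs that hold half of the products~\cite{DGK}. Feige~\cite{Feige} proved hardness within some constant, assuming that random 3SAT is hard to refute. Saket~\cite{Saket} excluded an approximation scheme, assuming that NP has no randomized subexponential time algorithms. These are the strongest previous lower bounds we know of.

Saket builds on Khot's quasi-random PCP~\cite{Khot}, as do the hardness results of Khot and Saket~\cite{KS} for bipartite expansion and of Hair and Sahai~\cite{HS} for quasi-random densest sub-hypergraph. These reductions take more than quasi-polynomial time. The last two compare how many tests lie \emph{entirely} inside a set, whereas we must also bound the number of tests that have even a small fraction of their elements in it. Recent preprints give NP-hardness of approximation for uniform sparsest cut~\cite{OpenAI} and, within some constant, for densest $k$-subgraph (see~\cite{Rashkovits}). We do not use them.

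Several of our techniques are borrowed. From Khot~\cite{Khot} we take the plan of starting from minimum distance, shortening the constraints by sum-check~\cite{LFKN}, and passing a random curve through a constraint. Determinants were used by Mao~\cite{Mao} to obtain many functions that are affine along an expanding family of lines, and alternating forms play that role here. Lemma~\ref{lem:lift} is a low-error agreement theorem in the spirit of~\cite{RazSafra,AS}. Planting one coordinate among many, as we do in Section~\ref{sec:tosmall}, follows Raghavendra and Steurer~\cite{RS}.

\section{Preliminaries}
\label{sec:prelim}

We use the model of~\cite{DIR}, with independent and identically distributed bidders.

\begin{definition}
An instance of \emph{i.i.d.\ signaling} consists of a finite set $\Omega$ of items with a distribution $p$, a number $n$ of bidders (in unary), a number $k$ of signals, and an explicitly listed distribution $\mathcal P$ over valuations $v:\Omega\to\mathbb R_+$. The valuations $v_1,\dots,v_n$ are drawn independently from $\mathcal P$.
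\end{definition}

A \emph{signaling scheme} $x$ announces signal $s$ with probability $x(\omega,s)$ when the item is $\omega$. In the ensuing second-price auction each bidder bids his conditional expected value, so
\begin{equation}\label{eq:welfare}
welfare(x)=\sum_s\ \Ex_{v_1,\dots,v_n}\ \max_{i}\ \sum_{\omega\in\Omega}x(\omega,s)\,p_\omega\, v_i(\omega).
\end{equation}
The revenue is given by the same expression with the second largest term in place of the maximum. The goal is to maximize one of these objectives over schemes with at most $k$ signals.

\begin{definition}
An instance of \emph{$k$-catalog segmentation} consists of a set $\Omega$ of customers, a set $T$ of products, the set $I_\tau\subseteq\Omega$ of customers who like each product $\tau$, and an integer $\nu$. The goal is to choose catalogs $T_1,\dots,T_k\subseteq T$, each of size $\nu$, maximizing
$\sum_{\omega\in\Omega}\max_s|\{\tau\in T_s:\omega\in I_\tau\}|$.
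\end{definition}

The following well-known bounds are proved in Appendix~\ref{app:trivial}.

\begin{lemma}\label{lem:trivial}
The scheme with a single signal is a $k$-approximation for both welfare and revenue. The catalog of the $\nu$ most popular products is a $k$-approximation for $k$-catalog segmentation.
\end{lemma}

Our reductions take a SAT formula $\Psi$ and an accuracy parameter, $\eps$ or $\eta$, which is the reciprocal of an integer that is at least $10$. We write $\polylog$ for any quantity bounded by a fixed polynomial in $\log|\Psi|$ and the logarithm of this integer. We write QP for the class of problems solvable in deterministic quasi-polynomial time. For a function $g$ and a set or multiset $\D$ in its domain, $\D(g)$ denotes the average of $g$ over $\D$, and $\bar g$ denotes its average over the whole domain.

We use the Schwartz--Zippel lemma freely. Our starting point is the following form of the theorem of Austrin and Khot~\cite[Theorem 1.1 and Section 3.2]{AK}.

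\begin{theorem}[\cite{AK}]\label{thm:AK}
There are a constant $\gamma>0$ and a deterministic polynomial-time reduction from SAT to binary linear codes with the following properties. If $\Psi$ is satisfiable, some nonzero codeword has relative weight at most $1/4$. Otherwise every nonzero codeword has relative weight at least $1/4+\gamma$.
\end{theorem}

\section{Constrained Signaling with I.I.D.\ Valuations}
\label{sec:iid}

In this section we show that Lemma~\ref{lem:trivial} is the best possible. Formally, we prove the following two theorems. In both, the input is $\Psi$, $\eps$, and an integer $k$ with $2\le k\le1/\eps$.

\begin{theorem}\label{thm:signal}
In deterministic time $\exp(\polylog)$ one can compute an instance of i.i.d.\ signaling, with uniform $p$ and valuations in $\{0,1\}$, in which revealing nothing has welfare and revenue $\sigma>0$, and such that:
\begin{itemize}
\item If $\Psi$ is satisfiable, some deterministic scheme with $k$ signals has revenue, and hence welfare, at least $(1-\eps)k\sigma$.
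\item Otherwise, every scheme with at most $1/\eps$ signals has welfare, and hence revenue, at most $(1+\eps)\sigma$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:catalog}
In deterministic time $\exp(\polylog)$ one can compute an instance of catalog segmentation in which every single catalog has the same value $\sigma>0$, and such that:
\begin{itemize}
\item If $\Psi$ is satisfiable, some $k$ catalogs have value at least $(1-\eps)k\sigma$.
\item Otherwise, any $1/\eps$ catalogs have value at most $(1+\eps)\sigma$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
Assume $\mathrm{NP}\not\subseteq\mathrm{QP}$. The following hold for welfare and revenue in i.i.d.\ signaling, and for catalog segmentation.
\begin{enumerate}
\item For every fixed $k\ge2$ and $\eps>0$, there is no quasi-polynomial time $(k-\eps)$-approximation. This remains true if the algorithm may use any constant number of signals or catalogs.
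\item When $k$ is part of the input, there is no quasi-polynomial time $2^{(\log M)^{\gamma'}}$-approximation, where $M$ is the input size and $\gamma'>0$ is an absolute constant.
\end{enumerate}
\end{corollary}
\begin{proof}
The value of a given solution can be computed in polynomial time, since \eqref{eq:welfare} only involves order statistics of an explicit distribution. For the first claim, apply the theorems with a small enough constant accuracy. For the second, take $k=1/\eps=|\Psi|$, so that $\log M\le(\log|\Psi|)^{O(1)}$.
\end{proof}

\begin{remark}
An individually rational auction cannot earn more than the welfare. The upper bound in Theorem~\ref{thm:signal} therefore also applies to an auctioneer who may choose the auction format after each signal.
\end{remark}

The proof has three parts. Section~\ref{sec:fromsampler} derives both theorems from a statement about samplers. Section~\ref{sec:tosmall} reduces that statement to one about small sets, which we prove in Section~\ref{sec:small}.

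\subsection{Reduction to Recognizing Samplers}
\label{sec:fromsampler}

\begin{theorem}\label{thm:sampler}
Given $\Psi$, $\eps$ and $2\le k\le1/\eps$, in deterministic time $\exp(\polylog)$ one can compute a set $\Omega$, a list $(I_\tau)_{\tau\in T}$ of subsets of $\Omega$ of a common size $\Delta$, and a number $\delta\in(0,1)$ with $\delta\geq\exp(-\polylog)$, such that:
\begin{itemize}
\item If $\Psi$ is satisfiable, there are disjoint $B_1,\dots,B_k\subseteq\Omega$ such that, for each $s$, at least a $\delta$ fraction of the $\tau$ satisfy $|I_\tau\cap B_s|\ge(1-\eps)\Delta$.
\item Otherwise, for every $x:\Omega\to[0,1]$, at most an $\eps\delta$ fraction of the $\tau$ satisfy $|I_\tau(x)-\bar x|>\eps$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:signal}]
Apply Theorem~\ref{thm:sampler} with accuracy $\eps'=\eps^3/8$. The items are $\Omega$, with uniform $p$. There are $n=\lceil4/(\eps\delta)\rceil$ bidders, and the valuation of each is the indicator of $I_\tau$ for a uniformly random $\tau$. Without information every bidder bids $\sigma=\Delta/|\Omega|$.

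Suppose $\Psi$ is satisfiable. Announce $s$ on $B_s$, and announce $1$ on the remaining items. For a fixed $s$, the number of bidders with $|I_\tau\cap B_s|\ge(1-\eps')\Delta$ is binomial with mean at least $4/\eps$. By Chebyshev's inequality it is at least $2$ with probability at least $1-\eps/2$. Each signal therefore contributes at least $(1-\eps/2)(1-\eps')\sigma\ge(1-\eps)\sigma$ to the revenue.

Suppose $\Psi$ is unsatisfiable, and let $x_s=x(\cdot,s)$. Signal $s$ contributes $\sigma\Ex\max_iI_{\tau_i}(x_s)$ to \eqref{eq:welfare}. By a union bound over the bidders, this is at most $\sigma(\bar x_s+\eps'+n\eps'\delta)\le\sigma(\bar x_s+6\eps'/\eps)$. Since $\sum_s\bar x_s=1$ and there are at most $1/\eps$ signals, the welfare is at most $(1+\eps)\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:catalog}]
Use the same sets, with $\nu=\lceil\delta|T|\rceil$. Every catalog has value $\sigma=\nu\Delta$. If $\Psi$ is satisfiable, let $T_s$ consist of $\nu$ products with $|I_\tau\cap B_s|\ge(1-\eps')\Delta$, and mail it to $B_s$. If not, take any $1/\eps$ catalogs, and partition the customers into sets $B_s$ according to their best catalog. Applying Theorem~\ref{thm:sampler} to the indicator of $B_s$ gives
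\[
\sum_{\tau\in T_s}|I_\tau\cap B_s|\le\nu\Delta\left(\frac{|B_s|}{|\Omega|}+\eps'\right)+\eps'\nu\Delta .
\]
The sum over $s$ is at most $(1+2\eps'/\eps)\sigma\le(1+\eps)\sigma$.
\end{proof}

\subsection{Reduction to Small Sets}
\label{sec:tosmall}

It is enough to plant a single small set, and to control only functions whose mean is comparable to its density.

\begin{theorem}\label{thm:small}
Given $\Psi$ and $\eta$, in deterministic time $\exp(\polylog)$ one can compute a vector space $\Sigma$ over a finite field $\K$, a list of \emph{tests} $\D_\tau$, which are multisets in $\Sigma$ of a common size, and numbers $\beta\in[1/|\K|,\eta]$ and $\delta\in(0,1)$ with $\delta\geq\exp(-\polylog)$, such that:
\begin{itemize}
\item If $\Psi$ is satisfiable, some set $S\subseteq\Sigma$ of density at most $\beta$ contains at least a $\delta$ fraction of the tests.
\item Otherwise, for every $g:\Sigma\to[0,1]$ with $\bar g\le\beta/\eta$, at most an $\eta\delta$ fraction of the tests satisfy $\D_\tau(g)>\eta$.
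\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sampler}]
Apply Theorem~\ref{thm:small} with $\eta=\eps^2/4$. Call its completeness parameter $\delta_0$, and set $\delta=\delta_0/k$. We first construct multisets and then remove the multiplicities.

Let $\Omega=\Sigma\times\Sigma$. For $\omega=(X,X')$ and $u\in\K$, let $\omega_u=X+uX'$. When $\omega$ is uniform, the $\omega_u$ are uniform and pairwise independent. Let $\ell=\lfloor\eps/(k\beta)\rfloor$. Then $\ell\ge\eps^2/(2\beta)$ and $k\ell\le|\K|$, so we may fix disjoint sets $U_1,\dots,U_k\subseteq\K$ of size $\ell$. For each $\tau$ and $s\le k$, let $\D_{\tau,s}$ be the multiset of items $(X-uX',X')$ with $u\in U_s$, $X\in\D_\tau$ and $X'\in\Sigma$. In a random such item, $\omega_u=X$ and each other coordinate is uniform.

Suppose $\Psi$ is satisfiable. Let $B_s$ be the set of $\omega$ for which $s$ is the unique index with $\{\omega_u:u\in U_s\}\cap S\neq\emptyset$. These sets are disjoint. If $\D_\tau\subseteq S$, then a random element of $\D_{\tau,s}$ lies in $B_s$ with probability at least $1-k\ell\beta\ge1-\eps$. For each $s$, this accounts for a $\delta$ fraction of all the multisets.

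Suppose $\Psi$ is unsatisfiable, and let $x:\Omega\to[0,1]$. Put $x_u(X)=\Ex[x(\omega)\mid\omega_u=X]-\bar x$. By pairwise independence, the functions $x_u(\omega_u)$ are the projections of $x$ onto mutually orthogonal subspaces, so $\sum_u\Ex[x_u^2]\le1$. Let $g_s=\frac1\ell\sum_{u\in U_s}x_u$. Then $g_s^2$ takes values in $[0,1]$ and has mean at most $1/\ell\le\beta/\eta$. For all but an $\eta\delta_0\le\eps\delta/4$ fraction of the $\tau$, it follows that
\[
|\D_{\tau,s}(x)-\bar x|=|\D_\tau(g_s)|\le\D_\tau(g_s^2)^{1/2}\le\eps/2 .
\]

The multisets have a common size $\Delta$. By repeating their elements we may assume $\Delta\ge1+16/(\eps^3\delta)$. Let $R$ be a field with $\Delta\le|R|<2\Delta$, and fix distinct $z_1,\dots,z_\Delta\in R$. Replace $\Omega$ by $\Omega\times R$. Replace each multiset $\{\omega^1,\dots,\omega^\Delta\}$ by the sets $\{(\omega^i,az_i+a'):i\le\Delta\}$, one for each $a,a'\in R$ with $a\ne0$. The satisfiable case is preserved by the sets $B_s\times R$.

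For the other case, take $x:\Omega\times R\to[0,1]$ and let $x'(\omega)$ be the average of $x(\omega,\cdot)$. For random $(a,a')$, the variable $x(\omega^i,az_i+a')$ has mean $x'(\omega^i)$. For $i\neq j$, the pair $(az_i+a',az_j+a')$ is a uniform pair of distinct elements, so all covariances are at most $1/(|R|-1)$. The average of $x$ over the new set thus has variance at most $2/(\Delta-1)$. By Chebyshev's inequality it is within $\eps/2$ of the average of $x'$ over the multiset, except with probability $\eps\delta/2$. Applying the previous bound to $x'$ completes the proof.
\end{proof}

\section{Hardness of Finding Small Sets}
\label{sec:small}

In this section we prove Theorem~\ref{thm:small}. We use two fields of characteristic two, a small field $\F$ of size $h$ and a much larger extension $\K$ of size $q$. Let $\Tr:\K\to\F$ be the trace, and let $\chi(a)=(-1)^{\Tr_{\K/\F_2}(a)}$.

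Let $V=\K^N$. A \emph{frame} is a tuple $X\in V^\kappa$, viewed as a matrix with $\kappa$ columns. A \emph{$j$-form} is an alternating $\K$-multilinear map $V^j\to\K$, and a \emph{form} is a $\kappa$-form. Thus $f(XU)=\det(U)f(X)$ for every form $f$ and every $\kappa\times\kappa$ matrix $U$. Our ground set is $\Sigma=V^\kappa$. The planted set will be $\{X:\Tr f(X)=0\}$, where $f$ encodes a light codeword.

We first give some intuition. A test is a curve parametrized by the small field. Along it $\Tr f$ is a low-degree polynomial, which vanishes identically with a probability $\delta$ that does not depend on $q$. We must show that an arbitrary small set catches far fewer tests than this, and three features of the construction make that possible.

First, $f$ is linear in the last vector of a frame once the others are fixed. The tests are invariant under $\SL_\kappa(\K)$, so a set cannot tell which vectors were fixed, and fixing them changes its density by only about $q^{-1/2}$. We choose $q$ after $\delta$, so such errors cost nothing. Second, the last vector moves along a curve of much higher degree $e$ than the others. This makes the points of a test $e$-wise independent while raising the degree of $\Tr f$ only additively. A constant-factor saving at each point then outweighs all other costs. Third, that saving is unavailable only for sets that correlate with a nonzero form. We defeat these by passing the curve through a constraint that nonzero forms rarely satisfy.

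\subsection{Short Constraints on Forms}

Let $2^m$ be at least the length of the code in Theorem~\ref{thm:AK}, with $1\le m=O(\log|\Psi|)$. Set $\kappa=2m+1$ and $N=7m+1$. A \emph{constraint} is a tuple $\Gamma=(X_1,\dots,X_r)$ of frames, and we write $f(\Gamma)=\sum_if(X_i)$.

\begin{lemma}\label{lem:constraints}
For $\xi\in(0,1/2)$ there are $r=O(m+\log(1/\xi))$ and $c\ge\xi^{O(1)}$, both independent of $q$, and a distribution over constraints of length $r$ such that:
\begin{itemize}
\item If $\Psi$ is satisfiable, some form $f\ne0$ has $\Pr[f(\Gamma)=0]\ge c$.
\item Otherwise, every form $f\ne0$ has $\Pr[f(\Gamma)=0]\le\xi c+O(m)/q$.
\end{itemize}
The constraint is efficiently computable from $\mathrm{poly}(r)$ uniformly random field elements and coordinates of the code.
\end{lemma}
\begin{proof}
Let $H$ be a $2^m\times2^m$ binary matrix whose kernel is the code, padded with zeros. Index its rows and columns by $\{0,1\}^m$, and let $\tilde H(x,y)$ be its multilinear extension. The kernel of $H$ over $\K$ has the same minimum distance as over $\F_2$, as one sees by expanding a vector in a basis of $\K$ over $\F_2$.

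Write $V=V_0\oplus\dots\oplus V_{2m}$, where $V_0$ has basis $e_0,\dots,e_m$ and every other $V_j$ is a copy of $\K^3$. Let $v_j(z)=(1,z,z^2)\in V_j$. For a form $f$ and $0\le i\le m$, define the polynomial
\[
G_i(x,y)=f\bigl(e_i,\,v_1(x_1),\dots,v_m(x_m),\,v_{m+1}(y_1),\dots,v_{2m}(y_m)\bigr),
\]
and put $G_{m+1}=0$. Consider the following conditions on $f$.
\begin{enumerate}
\item[(a)] For each $j$, $f$ vanishes on all frames whose first two vectors lie in $V_j$.
\item[(b)] $G_0(x,y)=G_0(0,y)$, and $G_0=(1-y_i)\,G_0|_{y_i=0}+y_i\,G_0|_{y_i=1}$ for $1\le i\le m$.
\item[(c)] $G_1=\tilde HG_0$, and $G_{i+1}=G_i|_{y_i=0}+G_i|_{y_i=1}$ for $1\le i\le m$.
\end{enumerate}
A form satisfying (a) is determined by its restriction to $V_0\times\dots\times V_{2m}$, and this restriction can be any multilinear map. Such forms therefore correspond bijectively to tuples $(G_0,\dots,G_m)$ of polynomials of degree at most two in each variable. Condition (b) says that $G_0$ is the multilinear extension in $y$ of a vector $w\in\K^{2^m}$. Condition (c) then determines $G_1,\dots,G_m$, and its last equation says that $Hw=0$. So the forms satisfying (a)--(c) are in linear bijection with the kernel of $H$ over $\K$.

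The conditions amount to $O(m)$ polynomial identities of degree at most $7m$. At any point, the difference between the two sides of an identity is a known linear combination of at most three values of $f$. Evaluate each such difference at a random point. Also evaluate $G_0(0,y)$ at $R$ independent random coordinates $y$ of the unpadded code, where $R$ is least with $(1-\gamma)^R\le\xi$. Take a uniformly random $\K$-linear combination of all these quantities. After absorbing the coefficients into the frames, it equals $f(\Gamma)$ for a constraint $\Gamma$ of length $O(m+R)$ that does not depend on $f$.

Let $c=(3/4)^R$. The form of a nonzero codeword of relative weight at most $1/4$ satisfies $\Gamma$ with probability at least $c$. A form violating one of (a)--(c) satisfies $\Gamma$ with probability $O(m)/q$. If $\Psi$ is unsatisfiable, any other nonzero form satisfies $\Gamma$ with probability at most $(3/4-\gamma)^R+1/q\le\xi c+1/q$.
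\end{proof}

The values $f(X_i)$ may satisfy other linear relations besides the intended one. The next lemma removes all those with coefficients in the small field.

\begin{lemma}\label{lem:hide}
Let $b=\kappa r+1$ and $q\ge b$. There is an efficient randomized map from constraints $\Gamma$ of length $r$ to tuples of frames $(Y_1,\dots,Y_b)$, using $\mathrm{poly}(b)$ random field elements, such that:
\begin{enumerate}
\item $\sum_jf(Y_j)=f(\Gamma)$ for every form $f$.
\item For every $\Gamma$ and every form $f\ne0$, except with probability $O(b^2h^b/q)$, we have $\sum_j\alpha_jf(Y_j)\ne0$ for all non-constant $\alpha\in\F^b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix distinct $a_1,\dots,a_r\in\K$. Draw a uniform frame $X_*$, and let $X(s)$ be the frame-valued polynomial of degree at most $r$ with $X(a_i)=X_i$ whose coefficient of $s^r$ is $X_*$. Draw $s_1,\dots,s_b\in\K$ uniformly. If they are not distinct, which has probability at most $b^2/q$, use fixed distinct values instead. Put
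\[
\mu_j=\frac{M_j}{\prod_{l\ne j}(s_j-s_l)},\qquad M_j=\sum_{i=1}^r\prod_{l\ne j}(a_i-s_l),
\]
and let $Y_j$ be $X(s_j)$ with its first vector multiplied by $\mu_j$. The polynomial $Q(s)=f(X(s))$ has degree less than $b$. Lagrange interpolation gives $\sum_j\mu_jQ(s_j)=\sum_iQ(a_i)$, which is the first claim.

Now let $f\ne0$. The coefficient of $s^{\kappa r}$ in $Q$ is $f(X_*)$, so $Q\ne0$ except with probability $\kappa/q$. Fix such a $Q$ and a non-constant $\alpha$, say with $\alpha_1\ne\alpha_2$. Multiplying $\sum_j\alpha_j\mu_jQ(s_j)$ by the Vandermonde product of $s_1,\dots,s_b$ gives the polynomial
$\sum_j\alpha_jQ(s_j)M_jW_j$
of degree $O(b^2)$, where $W_j$ is the Vandermonde product of the variables other than $s_j$. (Signs do not matter in characteristic two.)

Substituting $s_1=s_2$ kills the terms with $j\ge3$ and leaves $(\alpha_1+\alpha_2)Q(s_2)M_1W_1$. Each factor is a nonzero polynomial in $s_2,\dots,s_b$. For $M_1$, this follows by setting $s_l=a_l$ for $2\le l\le r$ and giving the other variables values different from $a_1$. So the sum vanishes with probability $O(b^2/q)$, and a union bound over $\alpha$ finishes the proof.
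\end{proof}

\subsection{The Tests}
\label{sec:tests}

We now fix the parameters, in order. Let
\[
C=\frac2\eta,\qquad\theta=\frac{\eta^3}{200},\qquad L=\frac{16C}{\theta^2},\qquad\xi=\frac{\eta}{16L}.
\]
Take $r$ and $c$ from Lemma~\ref{lem:constraints}, and let $b=\kappa r+1$ and $D=\kappa b$. For a power of two $h$, let
\[
e=5D\log_2h+\left\lceil\log_2\frac4{\eta c}\right\rceil,\qquad d=D+e,\qquad\delta=c\,h^{-5(d-1)},\qquad\beta=\frac2h .
\]
We choose the least $h$ with
\begin{equation}\label{eq:h}
h\ \ge\ \max\left\{2b,\ \frac{8Ld}{\eta},\ \frac{16L}{\eta c},\ \frac{6(3C/\theta)^4}{C\theta^2}\right\}.
\end{equation}
Since $d$ grows only logarithmically with $h$, we have $h=\mathrm{poly}(m,1/\eta)$, $d=\polylog$ and $\delta\geq\exp(-\polylog)$.

None of these parameters depends on $q$. Call a quantity \emph{negligible} if it is at most $W/q$ for some $W=\exp(\polylog)$ that is independent of $q$. We take $q=\exp(\polylog)$ to be a power of $h$ so large that each negligible quantity below is at most $\eta\delta/100$ and each stated lower bound on $q$ holds.

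Fix distinct $t_1,\dots,t_b\in\F$. Let $Z(t)=\prod_j(t-t_j)$ and $\F^\circ=\F\setminus\{t_1,\dots,t_b\}$, so that $|\F^\circ|\ge h/2$. Our list contains one test for each outcome of the random choices in Algorithm~\ref{alg:test}. These outcomes are equally likely, and the list can be written down in time $\exp(\polylog)$.

\begin{algorithm}
\caption{Algorithm for drawing a test $\D_\tau$}
\label{alg:test}
\begin{algorithmic}[1]
\STATE Draw $\Gamma$ as in Lemma~\ref{lem:constraints}, and then $(Y_1,\dots,Y_b)$ as in Lemma~\ref{lem:hide}.
\STATE Draw a uniform frame $Y_*$. Let $Y(t)=Y_0(t)+Z(t)Y_*$, where $Y_0$ is the frame-valued polynomial of degree less than $b$ with $Y_0(t_j)=Y_j$. Write $Y(t)=(A(t),z(t))$, where $z(t)$ is the last vector.
\STATE For $i=1,\dots,5$, draw a uniform $\lambda_i\in\K$ and a uniform polynomial $u_i(t)$ of degree less than $e$ with coefficients in $V$. Let $w_i(t)=\lambda_iz(t)+Z(t)u_i(t)$.
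\STATE Output the multiset of frames $\bigl(A(t),\ \sum_ia_iw_i(t)\bigr)U$, over all $t\in\F^\circ$, $a\in\F^5$ and $U\in\SL_\kappa(\K)$.
\end{algorithmic}
\end{algorithm}

The \emph{view} of a form $f$ on a test is the tuple of polynomials
\[
P_i(t)=\Tr f(A(t),w_i(t))\in\F[t],\qquad i=1,\dots,5,
\]
where the trace is applied to the coefficients. Each $P_i$ has degree less than $(\kappa-1)b+b+e=d$. The next lemma says that the constraint is essentially the only thing that affects the probability of a zero view.

\begin{lemma}\label{lem:view}
For every form $f\ne0$, the probability $\pi_f$ that its view is zero satisfies
\[
h^{-5(d-1)}\Pr[f(\Gamma)=0]\ \le\ \pi_f\ \le\ h^{-5(d-1)}\Pr[f(\Gamma)=0]+h^{-5d}+\text{negligible}.
\]
\end{lemma}
\begin{proof}
Condition on Steps 1 and 2. The polynomial $P_i$ is an $\F$-linear function of $(\lambda_i,u_i)$. So $P_1,\dots,P_5$ are independent and uniform in one $\F$-vector space $\mathcal W$, and the view is zero with probability $h^{-5\dim\mathcal W}$. Note that $P_i(t_j)=\Tr(\lambda_if(Y_j))$. If $f(\Gamma)=0$, then $\sum_jP_i(t_j)=0$, so $\dim\mathcal W\le d-1$. This gives the lower bound.

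For the upper bound, let $Q(t)=f(Y(t))$. We claim that, except with negligible probability, the second conclusion of Lemma~\ref{lem:hide} holds, $Q$ has degree exactly $D$, and no irreducible polynomial of $\F[t]$ divides $Q$. The coefficient of $t^D$ in $Q$ is $f(Y_*)$, which vanishes with probability at most $\kappa/q$. The factors $t-t_j$ are excluded by Lemma~\ref{lem:hide}, since $Q(t_j)=f(Y_j)$. Any other monic irreducible has a root $\zeta$ in the algebraic closure with $Z(\zeta)\ne0$. Then $Q(\zeta)$ is a polynomial of degree $\kappa$ in $Y_*$ with top part $Z(\zeta)^\kappa f(Y_*)$, so it vanishes with probability at most $\kappa/q$. There are at most $h^{D+1}$ monic irreducibles of degree at most $D$, and the claim follows.

Assume these properties. Expand $Q$ in a basis of $\K$ over $\F$. Its components $Q_1,Q_2,\ldots\in\F[t]$ have no common factor, and one of them, say $Q_1$, has degree $D$. Take $\lambda_i=0$ and $u_i(t)=\phi(t)z(t)$, where $\phi\in\K[t]$ has degree less than $e-b$. Expanding $\phi$ in the trace-dual basis gives
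\[
P_i=Z\cdot\Tr(\phi Q)=Z\sum_l\phi_lQ_l ,
\]
where the $\phi_l\in\F[t]$ are arbitrary polynomials of degree less than $e-b$.

Every polynomial $P\in\F[t]$ of degree less than $e-b+D$ is such a sum $\sum_l\phi_lQ_l$. Indeed, write $P$ as a combination of the $Q_l$ by B\'ezout's identity, and reduce each $\phi_l$ with $l\neq1$ modulo $Q_1$, adjusting $\phi_1$. Since $e-b\ge D$, comparing degrees shows that $\deg\phi_1<e-b$ as well. Thus $\mathcal W$ contains the $(d-b)$-dimensional space of all polynomials of degree less than $d$ that vanish at $t_1,\dots,t_b$.

The evaluations of $\mathcal W$ at these points form the space $\{(\Tr(\lambda f(Y_j)))_j:\lambda\in\K\}\subseteq\F^b$. Its annihilator is the space of $\F$-linear relations among the $f(Y_j)$. By Lemma~\ref{lem:hide}, this has dimension one if $f(\Gamma)=0$ and dimension zero otherwise. So $\dim\mathcal W$ is $d-1$ in the first case and $d$ in the second.
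\end{proof}

The satisfiable case of Theorem~\ref{thm:small} now follows. Let $f$ be the form from Lemma~\ref{lem:constraints}, and let $S=\{X:\Tr f(X)=0\}$. If $f(A,\cdot)\ne0$, then $f(A,z)$ is uniform in $\K$ for uniform $z$. So $S$ has density at most $1/h+\kappa/q\le\beta$. Every test on which $f$ has zero view lies in $S$, and by Lemma~\ref{lem:view} these are at least a $\delta$ fraction of the tests.

\subsection{Decoding Forms from Local Correlations}

For the unsatisfiable case we need to understand the Fourier coefficients of a function when all but its last argument are fixed. We show that the large ones almost always come from a short global list of forms. Call a function $g$ on $V^j$ \emph{invariant} if $g(XU)=g(X)$ for all $U\in\SL_j(\K)$.

\begin{lemma}\label{lem:mix}
Let $j\ge2$ and let $g:V^j\to[-1,1]$ be invariant. The conditional expectation of $g$ given its first $j-1$ arguments has variance at most $1/q$. The same holds given any fewer of them.
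\end{lemma}
\begin{proof}
The characters of $V^j$ are $\chi(\sum_iy_i(x_i))$, indexed by tuples $y\in(V^*)^j$ of $\K$-linear functionals. The Fourier coefficients of $g$ are constant on each orbit $\{yU:U\in\SL_j(\K)\}$. Taking the conditional expectation keeps exactly the characters with $y_j=0$. For uniform $U$, the last entry of $yU$ is $\sum_ia_iy_i$ with $a$ uniform in $\K^j\setminus\{0\}$. If $y\ne0$, it vanishes with probability at most $(q^{j-1}-1)/(q^j-1)\le1/q$. So at most a $1/q$ fraction of each nonzero orbit survives, and Parseval's identity gives the claim.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $1\le j<N$, $0<\rho\le1/2$ and $q>2(N+2)\rho^{-5N-7}$. Let $g:V^{j+1}\to[-1,1]$ be invariant. For a $(j+1)$-form $\Phi$, a vector $x$ and a $j$-form $\phi$, put
\[
T(\Phi)=\Ex_{X}\ g(X)\chi(\Phi(X)),\qquad T_x(\phi)=\Ex_{Y\in V^j}\ g(x,Y)\chi(\phi(Y)).
\]
Then all but a $\rho$ fraction of the vectors $x$ have the following property. Every $\phi$ with $|T_x(\phi)|\ge\rho$ equals $\Phi(x,\cdot)$ for some $\Phi$ with $|T(\Phi)|\ge|T_x(\phi)|-\rho$.
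\end{lemma}
\begin{proof}
Suppose that the property fails on a set $B$ of density more than $\rho$. For $x\in B$, choose an offending $\phi_x$, and let $\sigma(x)$ be the sign of $T_x(\phi_x)$. For $x\notin B$, let $\phi_x=0$ and $\sigma(x)=0$. Throughout, $w$ is uniform in $V^{j-1}$.

\emph{Step 1: $\phi_x(x,\cdot)=0$.} The substitution $x'\mapsto x'+tx$ does not change $g(x,x',w)$. Averaging over $t\in\K$ gives $|T_x(\phi_x)|\le\Pr_w[\phi_x(x,w)=0]$. If $\phi_x(x,\cdot)\ne0$, this is at most $(j-1)/q<\rho$, a contradiction.

\emph{Step 2: many pairs agree.} Using invariance under $x\mapsto x+tx'$, we have
\[
\rho^2\le\Ex_x\,\sigma(x)T_x(\phi_x)=\Ex_{x,x',w}\ g(x,x',w)\ \Ex_t\ \sigma(x+tx')\,\chi\bigl(\phi_{x+tx'}(x',w)\bigr).
\]
By Cauchy--Schwarz, writing $u=x+tx'$ and $u'=x+t'x'$,
\[
\rho^4\le\Ex_{x,x',w,t,t'}\ \sigma(u)\sigma(u')\,\chi\bigl(\phi_u(x',w)+\phi_{u'}(x',w)\bigr).
\]
Given $t\ne t'$, the pair $(u,u')$ is uniform, and $x'=s(u+u')$ with $s=1/(t+t')$. By Step 1, the argument of $\chi$ is $s\cdot(\phi_u(u',w)+\phi_{u'}(u,w))$. Moreover $s$ is uniform in $\K^*$ and independent of $(u,u',w)$, and the average of $\chi(sa)$ over $s$ is $-1/(q-1)$ when $a\ne0$. Hence the event
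\[
\mathcal E(u,u',w):\qquad u,u'\in B\quad\text{and}\quad\phi_u(u',w)=\phi_{u'}(u,w)
\]
has probability at least $\rho^4-2/q\ge\rho^5$, for independent uniform $u,u',w$.

\emph{Step 3: the map $x\mapsto\phi_x$ is often linear.} Let $\zeta=\rho^{5(N+1)}$, and draw $u_0,\dots,u_N\in V$ independently. By Jensen's inequality, $\mathcal E(u_i,u',w)$ holds for all $i$ with probability at least $\zeta$. Except with probability $2/q$, the vectors $u_1,\dots,u_N$ form a basis. In that case write $u_0=\sum_{i\geq1}a_iu_i$ and let $\phi'=\phi_{u_0}-\sum_{i\ge1}a_i\phi_{u_i}$.

Since $\phi_{u'}(\cdot,w)$ is linear, the $N+1$ events together imply $\phi'(u',w)=0$. But $\phi'$ depends only on $u_0,\dots,u_N$, so if it is nonzero then this has probability at most $j/q$. Thus with probability at least $\zeta-(j+2)/q\ge\zeta/2$, we have a basis, $u_0\in B$, and $\phi'=0$. Fix a basis for which this holds with probability at least $\zeta/2$ over $u_0$. Define a multilinear map by $\Phi(\sum_ia_iu_i,\cdot)=\sum_ia_i\phi_{u_i}$. Then $\Phi(x,\cdot)=\phi_x$ on a set $B'\subseteq B$ of density at least $\zeta/2$.

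\emph{Step 4: $\Phi$ is a form with large correlation.} For each fixed $w$, the quadratic polynomial $x\mapsto\Phi(x,x,w)$ vanishes on $B'$ by Step 1. Since $\zeta/2>2/q$, it is identically zero. As $\Phi$ is also alternating in its last $j$ arguments, it is a $(j+1)$-form. So $g\cdot\chi(\Phi)$ is invariant. By Lemma~\ref{lem:mix} and Chebyshev's inequality, $|T_x(\Phi(x,\cdot))-T(\Phi)|\le\rho$ for all but a $1/(q\rho^2)<\zeta/2$ fraction of the $x$. Some such $x$ lies in $B'$, which contradicts the choice of $\phi_x$.
\end{proof}

Let $\mathcal G$ be the group of $\kappa\times\kappa$ matrices over $\K$ with determinant in $\F^*$. For a function $g$ on frames and $A\in V^{\kappa-1}$, write $g_A=g(A,\cdot)$ and $\hat g_A(y)=\Ex_zg_A(z)\chi(y(z))$ for $y\in V^*$. Let
\[
\Lambda_A=\{y\ne0:|\hat g_A(y)|\ge\theta/h\}.
\]
We summarize this subsection in the following lemma.

\begin{lemma}\label{lem:list}
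Let $g:V^\kappa\to[0,1]$ be $\mathcal G$-invariant with $\bar g\le C/h$. There is a list $\mathcal L$ of at most $L$ nonzero forms such that all but an $\eta\delta/(4h)$ fraction of the $A\in V^{\kappa-1}$ are \emph{good}, meaning that:
\begin{enumerate}
\item $g_A$ has mean at most $2C/h$.
\item Every $y\in\Lambda_A$ equals $a\,f(A,\cdot)$ for some $f\in\mathcal L$ and $a\in\F^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the nonzero forms $f$ with $|\Ex[g\chi(f)]|\ge\theta/(2h)$, and let $M$ be their number. Any nonzero form satisfies $\Ex\chi(f)=\Pr_A[f(A,\cdot)=0]\le\kappa/q$. Applying this to differences of forms, and choosing signs suitably, Cauchy--Schwarz gives
\[
\left(\frac{M\theta}{2h}\right)^2\le\Bigl(\Ex\bigl[g\textstyle\sum_f\pm\chi(f)\bigr]\Bigr)^2\le\displaystyle\frac Ch\left(M+\frac{M^2\kappa}q\right).
\]
For $q\ge8C\kappa h/\theta^2$ this yields $M\le8Ch/\theta^2$. By $\mathcal G$-invariance, this set of forms is closed under multiplication by $\F^*$. It therefore splits into at most $M/(h-1)\le L$ classes, and we let $\mathcal L$ contain one form from each.

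By Lemma~\ref{lem:mix}, the first condition fails for at most an $h^2/q$ fraction of the $A$. For the second, let $\rho=\min\{\theta/(2h\kappa),\ \eta\delta/(8h\kappa)\}$. The lower bound on $q$ required by Lemma~\ref{lem:lift} is then $\exp(\polylog)$. Write $A=(x_1,\dots,x_{\kappa-1})$. For each $j=1,\dots,\kappa-1$, apply that lemma to the invariant function $g(x_1,\dots,x_{\kappa-j-1},\cdot)$ on $V^{j+1}$. For all but a $\kappa\rho$ fraction of the $A$, the vector $x_{\kappa-j}$ has the stated property for every $j$.

For such an $A$, any $y\in\Lambda_A$ is a $1$-form that lifts successively to a $2$-form, a $3$-form, and so on, losing at most $\rho$ in correlation at each step. The result is a form $f$ with $f(A,\cdot)=y$ and $|\Ex[g\chi(f)]|\ge\theta/h-\kappa\rho\ge\theta/(2h)$. It is nonzero because $y$ is, so it is a multiple of a member of $\mathcal L$. Finally, $\kappa\rho+h^2/q\le\eta\delta/(4h)$.
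\end{proof}

\subsection{Soundness}

We first analyze a single point of the curve. The planted set contains the $\F$-span of five random vectors with probability about $h^{-5}$. The next lemma says that, unless a large Fourier coefficient is responsible, even a small fraction of the span is captured with a much lower probability.

\begin{lemma}\label{lem:local}
Let $g$ be as in Lemma~\ref{lem:list}, let $A$ be good, and let $w_1,\dots,w_5\in V$ be independent and uniform. Except with probability $(\eta/16)h^{-5}$, at least one of the following holds.
\begin{enumerate}
\item Some $y\in\Lambda_A$ has $\Tr y(w_i)=0$ for all $i$.
\item $\Ex_{a\in\F^5}\,g_A(\sum_ia_iw_i)\le\eta/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $a\cdot w=\sum_ia_iw_i$, and let
\[
G=g_A-\hat g_A(0)-\sum_{y\in\Lambda_A}\hat g_A(y)\chi(y(\cdot)).
\]
Like $g_A$, the function $G$ is invariant under multiplication by $\F^*$. It has mean zero. Since $\sum_y\hat g_A(y)^2\le2C/h$, we have
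\[
\sum_y\hat G(y)^4\le\frac{\theta^2}{h^2}\cdot\frac{2C}h,\qquad\|G\|_\infty\le1+\frac h\theta\cdot\frac{2C}h\le\frac{3C}\theta .
\]
The average of $\chi(y(a\cdot w))$ over $a$ is zero unless $\Tr y(w_i)=0$ for all $i$. So when the first alternative fails, the average in the second is $\hat g_A(0)+\Ex_aG(a\cdot w)$. By \eqref{eq:h}, $\hat g_A(0)\le2C/h\le\eta/4$. It remains to bound the probability that $\Ex_aG(a\cdot w)>\eta/4$.

The fourth moment of this quantity is the average, over $a^1,\dots,a^4\in\F^5$, of $\Ex_w\prod_jG(a^j\cdot w)$. There are three cases.
\begin{itemize}
\item Some $a^j$ is outside the span of the other three. Then $a^j\cdot w$ is uniform and independent of the other three points, and the term is zero.
\item The vectors $a^1,a^2,a^3$ are independent, and $a^4$ is a combination of them with nonzero coefficients. This has probability at most $h^{-2}$. By $\F^*$-invariance, the term is $\Ex[G(z_1)G(z_2)G(z_3)G(z_1+z_2+z_3)]=\sum_y\hat G(y)^4$.
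\item The four vectors have rank at most two. This has probability at most $6h^{-6}$, and the term is at most $\|G\|_\infty^4$.
\end{itemize}
By \eqref{eq:h}, the fourth moment is at most $2C\theta^2h^{-5}+6(3C/\theta)^4h^{-6}\le3C\theta^2h^{-5}$. Markov's inequality bounds the probability by $3C\theta^2(4/\eta)^4h^{-5}\le(\eta/16)h^{-5}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
The satisfiable case was proved in Section~\ref{sec:tests}. Suppose that $\Psi$ is unsatisfiable, and let $g:\Sigma\to[0,1]$ have $\bar g\le\beta/\eta=C/h$. Every test is invariant under $\mathcal G$, because it is invariant under $\SL_\kappa(\K)$ and under scaling the coefficients $a$ by $\F^*$. Averaging $g$ over $\mathcal G$ therefore changes neither $\bar g$ nor any $\D_\tau(g)$, and we may assume that $g$ is $\mathcal G$-invariant. Then
\begin{equation}\label{eq:avg}
\D_\tau(g)=\Ex_{t\in\F^\circ}\ \Ex_{a\in\F^5}\ g_{A(t)}\Bigl(\sum_ia_iw_i(t)\Bigr).
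\end{equation}
Take $\mathcal L$ from Lemma~\ref{lem:list}. Call $t\in\F^\circ$ \emph{exceptional} if both alternatives of Lemma~\ref{lem:local} fail for $A(t)$ and $w_1(t),\dots,w_5(t)$. We bound the probabilities of three events.

\emph{Event 1: $A(t)$ is not good for some $t\in\F^\circ$.} Each such $A(t)$ is uniform, because $Y_*$ is uniform and $Z(t)\ne0$. So this event has probability at most $\eta\delta/4$.

\emph{Event 2: some $f\in\mathcal L$ has zero view.} By Lemmas~\ref{lem:constraints} and~\ref{lem:view}, and by \eqref{eq:h}, this has probability at most
\[
L\bigl(\xi c\,h^{-5(d-1)}+h^{-5d}\bigr)+\text{negligible}\ =\ L\delta\Bigl(\xi+\frac1{c\,h^5}\Bigr)+\text{negligible}\ \le\ \frac{\eta\delta}4 .
\]

\emph{Event 3: every $A(t)$ with $t\in\F^\circ$ is good, and at least $J=\eta|\F^\circ|/4$ points are exceptional.} Condition on Steps 1 and 2 of Algorithm~\ref{alg:test}, with all these $A(t)$ good, and on the $\lambda_i$. The tuples $(w_1(t),\dots,w_5(t))$ for $t\in\F^\circ$ are then uniform and $e$-wise independent. By Lemma~\ref{lem:local}, any $e$ given points are all exceptional with probability at most $\pi^e$, where $\pi=(\eta/16)h^{-5}$. By \eqref{eq:h} we have $e\le J/2$. Markov's inequality, applied to the number of $e$-sets of exceptional points, bounds the probability of the event by
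\[
\frac{\binom{|\F^\circ|}e\,\pi^e}{\binom{\lceil J\rceil}e}\le\left(\frac{|\F^\circ|\,\pi}{J-e}\right)^e\le\left(\frac{8\pi}\eta\right)^e=2^{-e}h^{-5e}\le\frac{\eta c}4\,h^{-5D}h^{-5e}\le\frac{\eta\delta}4 .
\]

Suppose that none of the three events occurs. If the first alternative of Lemma~\ref{lem:local} holds at $t$, then since $A(t)$ is good, $t$ is a common root of the view of some $f\in\mathcal L$. Each of these views is nonzero and has degree less than $d$. So there are at most $Ld\le\eta|\F^\circ|/4$ such points. Fewer than $\eta|\F^\circ|/4$ points are exceptional. At every other point, the inner average in \eqref{eq:avg} is at most $\eta/2$. Hence $\D_\tau(g)\le\eta$ for all but an $\eta\delta$ fraction of the tests.
\end{proof}

\section{Conclusions and Future Work}

With known valuations, an auctioneer can spend a budget of $k$ signals almost as well as possible. With an i.i.d.\ prior, no efficient algorithm has a better worst-case guarantee than ignoring the budget, unless NP has quasi-polynomial time algorithms. The same is true of a retailer with $k$ catalogs. Several questions remain.

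Do these results hold assuming only $\mathrm P\ne\mathrm{NP}$? We use quasi-polynomial size in an essential way, since both the dimension of the frames and the logarithm of the field size are polylogarithmic.

Our instances also have many bidders. What is the optimal ratio for a fixed number of i.i.d.\ bidders? And does the factor $k$ remain optimal when $k$ is a small power of the number of items? Our reduction only reaches $k=2^{(\log M)^{\gamma'}}$.

Finally, the hard priors are ones in which every bidder wants a tiny fraction of the items, and~\cite{CCDT} shows that this is necessary for hardness against quasi-polynomial time. It would be useful to identify natural conditions on such sparse priors under which good signals can be found.

\appendix

\section{Proof from Section~\ref{sec:prelim}}
\label{app:trivial}

\begin{proof}[Proof of Lemma~\ref{lem:trivial}]
Fix a scheme $x$, a signal $s$ and a valuation profile. Valuations are nonnegative and $x(\omega,s)\le1$, so for every bidder $i$,
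\[
\sum_\omega x(\omega,s)\,p_\omega v_i(\omega)\le\sum_\omega p_\omega v_i(\omega).
\]
The largest and second largest entries of a vector are monotone functions of it. So each of the $k$ signals contributes at most the welfare, or the revenue, of the scheme with a single signal.

For catalogs, bound each customer's maximum over the catalogs by their sum. The value of $T_1,\dots,T_k$ is then at most $\sum_s\sum_{\tau\in T_s}|I_\tau|$. Each of the $k$ inner sums is at most the value of the catalog of the $\nu$ most popular products.
\end{proof}

\end{document}
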